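\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Motivating Question}
\newtheorem{informal}[theorem]{Informal Theorem}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\x}{\mathbf x}
\newcommand{\h}{\mathsf h}
\newcommand{\la}{\lessapprox}
\newcommand{\ga}{\gtrapprox}

\title{The smallest curved Kakeya sets in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A curved Kakeya set in $\R^n$ has Hausdorff dimension at least
$\lceil (n+1)/2\rceil$. We show, for every $n\ge3$, that a real analytic family
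of curves attains this value if and only if it has a Kakeya set inside an
analytic submanifold of that dimension. For all other analytic families the
bound improves by a constant which depends only on $n$. Guo, Guth,
Nadjimzadah, Shen and Zhang proved such a dichotomy for semi-algebraic families
in $\R^3$, with a gain depending on the family. We also extend their
characterization of the totally geodesic condition from $\R^3$ to $\R^n$.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Informal introduction}

Consider a non-degenerate family of curves $\ell_{w,\xi}$ in $\R^n$, labelled by
a position $w\in\R^{n-1}$ and a direction $\xi\in\R^{n-1}$. A Kakeya set for the
family contains arcs in a set of directions of positive measure. For some
families all these arcs fit into a submanifold of dimension
$\lceil(n+1)/2\rceil$, and no family does better.

\begin{question}\label{q}
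Is compression into a submanifold the only way to reach the dimension
$\lceil(n+1)/2\rceil$? Can families without such a compression come arbitrarily
close to it?
\end{question}

The second main theorem of \cite{GGNSZ} answers the first question when $n=3$
and the family is analytic and semi-algebraic. We answer both in general.

\begin{informal}[Formally Theorem \ref{main}]
For an analytic family in $\R^n$, either some Kakeya set lies in a submanifold of
dimension $\lceil(n+1)/2\rceil$, or all Kakeya sets have dimension at least
$\lceil(n+1)/2\rceil+\kappa_n$. The constant $\kappa_n>0$ does not depend on the
family.
\end{informal}

\noindent\textbf{Why the gain is uniform:}
Compression is a system of differential equations for $w(\xi)$. Near a special
curve the system may be solvable to very high order without being solvable. Near
a generic curve, we show that this order is bounded in terms of $n$. The same
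holds at generic points of any submanifold of the space of curves. Hausdorff
dimension is countably stable, so only such points matter.

\medskip
\noindent\textbf{Why even dimensions are harder:}
When $n$ is odd, the curves through a point of a nearly extremal set are
transversal, and polynomial partitioning finds a submanifold. When $n$ is even,
they may instead fill a plane of dimension $n/2$. We measure how these planes
twist along a curve. Strong twisting forces the set of curves itself to be
algebraic. Weak twisting means that the planes are parallel for the spray of the
family. We then show that the Douglas and Weyl curvatures vanish on them, so that
they integrate, formally, to totally geodesic submanifolds.

\bigskip
\noindent\textbf{Notation.}
\begin{enumerate}
\item We put $m=n-1$ and $k=\lceil m/2\rceil$, so $k+1=\lceil(n+1)/2\rceil$.
\item Curves are labelled by $z=(w,\xi)\in\R^{2m}$, and points are
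$\x=(X,t)\in\R^m\times\R$.
\item The slope of a curve is $p=\partial_tX$. Analytic means real analytic.
\end{enumerate}

\subsection{Kakeya sets of least dimension: A brief review}

Bourgain \cite{Bou} discovered compression into a surface in $\R^3$. Wisewell
\cite{Wis} proved the lower bound $(n+1)/2$, and Bourgain and Guth \cite{BG}
proved $(n+2)/2$ for even $n$. See \cite{BG,GHI} for examples of equality.

Improvements are known in odd dimensions under non-compression hypotheses. They
were obtained in \cite{CGGHIW} for analytic translation-invariant phases, and in
\cite{DGGZ,GLX} for phases of finite contact order. A necessary and sufficient
condition was found in \cite{GGNSZ} for semi-algebraic families in $\R^3$. In
these results the gain depends on the family or on its contact order. Du
\cite{Du} constructed a family in $\R^3$ which does not compress into a surface
but has a Kakeya set of fractional dimension. Thus the second alternative of our
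dichotomy cannot be strengthened to full dimension.

For straight lines in $\R^4$, the value $3$ was passed in \cite{LT,GZ}. Recently
Nadjimzadah \cite{Nad} and He and Jian \cite{HJ} obtained much stronger
conclusions for special families, such as quadratic curves and phases satisfying
Bourgain's condition, by lifting them to lines in higher dimensions. We use no
Kakeya estimate other than the multilinear one.

\subsection{Statement of main theorems}

Let $\Omega\subset\R^{2m}$ be open, let $I$ be an open interval, and let
$\Phi(z,t)=(X(z,t),t)$ be defined on $\Omega\times I$. As in \cite{GGNSZ},
\emph{H\"ormander's condition} says that $\nabla_wX$ and
$\nabla_z(X,\partial_tX)$ are invertible. Locally the curves are then the
solutions of a system
\begin{equation}\label{ode}
\ddot X=F(\x,\dot X).
\end{equation}
The characteristic curves of H\"ormander-type phase functions are of this kind.

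\begin{definition}
A set $E\subset\R^n$ is a $\Phi$-Kakeya set if, for all $\xi$ in a set of
positive outer measure, there is $w$ such that $\{t:\Phi((w,\xi),t)\in E\}$ has
positive outer measure.
\end{definition}

This includes the Kakeya sets of \cite{GGNSZ}.

\begin{theorem}\label{main}
For every $n\ge3$ there is $\kappa_n>0$ such that the following are equivalent
for every analytic $\Phi$ satisfying H\"ormander's condition.
\begin{enumerate}
\item[(1)] Some $\Phi$-Kakeya set has Hausdorff dimension less than
$k+1+\kappa_n$.
\item[(2)] Some $\Phi$-Kakeya set has Hausdorff dimension $k+1$.
\item[(3)] There are an analytic map $w(\xi)$ on a non-empty open set and an open
interval $I'\subset I$ such that the points $\Phi((w(\xi),\xi),t)$, $t\in I'$,
lie in one analytic submanifold of dimension $k+1$.
\end{enumerate}
\end{theorem}

The implications $(3)\Rightarrow(2)\Rightarrow(1)$ are trivial.
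Sections \ref{s:alg}--\ref{s:even} prove $(1)\Rightarrow(3)$.

Our second theorem is much simpler. It removes the restriction $n=3$ from Part 1
of \cite[Theorem 1.33]{GGNSZ}. We use the geometric form of the \emph{totally
geodesic condition}: every tangent $2$-plane containing the direction of a curve
is tangent to a totally geodesic surface.

\begin{theorem}\label{tg}
Let $n\ge3$, and let $\Phi$ be smooth and satisfy H\"ormander's condition. Then
$\Phi$ satisfies the totally geodesic condition if and only if it is locally
projectively flat. For $n=3$, flatness already follows if at each of its points
every curve lies in five totally geodesic surfaces with distinct tangent planes.
\end{theorem}

\subsection{Future directions}

The constant $\kappa_n$ comes from compactness arguments, and we give no
numerical value for it. We do not determine the best constant, nor the least
dimension of Kakeya sets for a given family. Our proof also discards small sets
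of curves, so it does not extend the maximal function estimate of \cite{GGNSZ}.

\section{Examples}

\begin{example}[Compression in every dimension]
For Bourgain's curves $X=(w_1+t\xi_2+t^2\xi_1,\ w_2+t\xi_1)$, the choice
$w=(0,\xi_2)$ gives $X_1=tX_2$. Take $\lfloor m/2\rfloor$ such blocks, and add a
coordinate $w_m+t\xi_m$ if $m$ is odd. The resulting family satisfies (3).
\end{example}

\begin{example}[Rough extremal sets in even dimensions]\label{rough}
Take $n=4$ above, and $w=(f(\xi_3),\xi_2,g(\xi_3))$. For fixed $\xi_3$ the curves
lie in the surface $X_1-tX_2=f(\xi_3)$, $X_3=g(\xi_3)+t\xi_3$. Their union has
dimension $3$ whenever the graph of $(f,g)$ has box dimension $1$.
\end{example}

The second example explains why we must also look for compressions of only $m-1$
parameters.

\section{Proof of Theorem \ref{main}: A uniform algebraic obstruction}\label{s:alg}

\subsection{A bound for the number of prolongations}

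A \emph{germ field} is a field $K$ of germs of analytic functions at a point of
$\R^D$ which is closed under partial derivatives. Evaluation at the point embeds
$K$ in $\R$, and thereby orders it.

We recall two facts of differential algebra
\cite[Chapters III, IV]{Kol}, \cite[Chapters VIII, IX]{Rit}, \cite{Ros}.
Rank derivatives by total order, and then lexicographically.
\begin{itemize}
\item A prime differential ideal $\mathfrak p$ in characteristic zero has a
finite characteristic set $\mathcal A$. This set is autoreduced and coherent. The
product $H$ of its initials and separants is not in $\mathfrak p$. For each
$P\in\mathfrak p$, some $H^\nu P$ lies in the differential ideal generated by
$\mathcal A$.
\item (Riquier's theorem.) Let $\mathcal A$ be a coherent autoreduced set with
analytic coefficients. Suppose that, at some point, real values of the
derivatives occurring in $\mathcal A$ satisfy $\mathcal A=0$ and $H\ne0$. Then
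$\mathcal A$ has an analytic solution taking these values.
\end{itemize}

\begin{lemma}\label{prolong}
For every $N$ there is $r$ with the following property. Let $\mathcal P$ be a
system of differential polynomials over a germ field. Suppose that its order, its
degree, and its numbers of variables, unknowns and equations are at most $N$. If
the equations and their derivatives up to order $r$ are satisfied by a real jet
at the base point, then $\mathcal P$ has an analytic solution near that point.
\end{lemma}

\begin{proof}
Suppose that $(K_r,\mathcal P_r)$ is a counterexample for each $r$. Form the
ultraproducts $K^*$, $\mathcal P^*$ and $\R^*$. The jets define a ring
homomorphism $e$ from the differential polynomials over $K^*$ to $\R^*$. It
extends evaluation, and it kills all derivatives of $\mathcal P^*$. The Taylor
map
\[
f\longmapsto\sum_\alpha e(\partial^\alpha f)\,\lambda^\alpha/\alpha!
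\]
is a differential homomorphism to $\R^*[[\lambda]]$; compare \cite{LST}. Its
kernel is a prime differential ideal containing $\mathcal P^*$. Let $\mathcal A$
and $H$ be as above.

The fraction field of $\R^*[[\lambda]]$ can be ordered. Any ordering induces the
given one on $K^*$, because a series with positive constant term is a square. So
the finite algebraic system $\mathcal A=0$, $H\ne0$ is solvable in an ordered
extension of $K^*$. By Tarski's principle it is solvable in $\R^*$.

This solvability, the fact that $\mathcal A$ is autoreduced and coherent, and the
identities for $H^\nu P$ with $P\in\mathcal P^*$ involve finitely many
coefficients. They therefore descend to $K_r$ for some $r$. Riquier's theorem now
gives an analytic solution of $\mathcal P_r$, a contradiction.
\end{proof}

\subsection{Certificates of non-compression}

A \emph{chart} is a connected analytic submanifold $Z\subset\Omega$ which is a
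graph over an open part of a coordinate subspace containing all the
$\xi$-variables. A \emph{splitting} divides the coordinates of $Z$ as
$(\eta,\zeta)$, where $\eta$ consists of $d\in\{m-1,m\}$ of the $\xi$-variables.
Let $M_\nu(z,t,\zeta')$ be the minors of order $d-m+k+1$ of
$\nabla_\eta X+\nabla_\zeta X\,\zeta'$. A graph $\zeta=\zeta(\eta)$ is
\emph{compressing} if they vanish for $\zeta'=\nabla\zeta$. Thus $X(\cdot,t)$ has
rank at most $k$ on the graph if $d=m$, and at most $k-1$ if $d=m-1$. Write
$D_\eta$ for total derivatives.

\begin{proposition}\label{cert}
Suppose that (3) fails. Then there are countably many products $Z'\times I'$,
each of a closed cube in a chart and a closed interval, with the following
properties.
\begin{enumerate}
\item[(a)] For almost every $\xi$ and every $z=(w,\xi)\in\Omega$, the products
contain $(z,t)$ for all but countably many $t$.
\item[(b)] For every product and every splitting there is an identity
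\begin{equation}\label{sos}
1+\sum_l g_l^2=\sum_{\nu,j,\alpha}f_{\nu j\alpha}\,\partial_t^jD_\eta^\alpha M_\nu .
\end{equation}
Here $g_l$ and $f_{\nu j\alpha}$ are polynomials in the derivatives of $\zeta$,
with coefficients analytic near $Z'\times I'$. The orders, the degrees and the
number of terms are bounded in terms of $n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a chart $Z$. Let $R$ be the countable ring generated over $\mathbb Q$ by the
coordinates and all derivatives of $X|_{Z\times I}$. Call $(z_0,t_0)$
\emph{generic} if no non-zero element of $R$ vanishes there. At such a point the
fraction field $K$ of $R$ is a germ field.

Fix a splitting. Consider the following system $\mathcal P$ for a matrix function
$\zeta'(z,t)$: the equations $M_\nu=0$, the equation $\partial_t\zeta'=0$, and the
Frobenius conditions for $d\zeta=\zeta'\,d\eta$. A solution foliates an open part
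of $Z$ by compressing graphs. If $d=m-1$, take the union of the leaves through a
curve on which $\eta$ is constant and the remaining $\xi$-variable is a parameter.
This is a compressing graph with $d=m$. In either case the constant rank theorem
gives (3). So $\mathcal P$ has no solution. Let $r=r(n)$ be given by
Lemma \ref{prolong}.

We claim that the equations
\begin{equation}\label{jets}
\partial_t^jD_\eta^\alpha M_\nu=0,\qquad j+|\alpha|\le r,
\end{equation}
for the jet of a single graph have no solution in the real closure of $K$.
Otherwise a solution lies in a finite extension of $K$ inside $\R$. A primitive
element is a simple root of its minimal polynomial, so it extends to an analytic
germ. We obtain solutions of \eqref{jets} depending analytically on $(z,t)$. Take
their Taylor polynomials at the points with $\eta=\eta_0$ and $t=t_0$. The graphs
of these polynomials foliate a neighborhood of $z_0$ in $Z$. Their slope field
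satisfies $\mathcal P$ to order $r$ at $(z_0,t_0)$, contrary to
Lemma \ref{prolong}.

The real Nullstellensatz over the ordered field $K$ \cite[Chapter 4]{BCR} now
gives \eqref{sos} with positive weights in front of the squares. These weights
are squares of analytic germs, so they can be absorbed. The size of the identity
can be bounded by the size of \eqref{jets}, as one sees by applying the
Nullstellensatz to an ultraproduct of counterexamples.

Countably many products cover the generic points of $Z\times I$. Unless some
non-zero element of $R$ vanishes on all of $\{z\}\times I$, the point $(z,t)$ is
generic for all but countably many $t$. The excluded $z$ lie in countably many
analytic hypersurfaces of $Z$. Finally, any analytic submanifold is the union of
countably many charts and of the critical set of $\xi$, and the latter has a null
set of directions by Sard's theorem. Starting from $\Omega$, we obtain (a) by
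induction on the dimension.
\end{proof}

\section{Proof of Theorem \ref{main}: Counting tools}\label{s:tools}

\subsection{Exponents}

All objects in Sections \ref{s:tools}--\ref{s:even} depend on an index $i$, which
we suppress. In particular $\delta=\delta_i$ is a dyadic number tending to $0$.
Limits and assertions are understood along a fixed non-principal ultrafilter. We
write $A\la B$ if $A\le\delta^{-\epsilon}B$ for each fixed $\epsilon>0$, and
$A\approx B$ if also $B\la A$. ``Within $\delta^s$'' means at distance
$\la\delta^s$. A quantity is \emph{negligible} if its size is at most $\delta^c$
for some fixed $c>0$. The numbers of size $\la1$, modulo the negligible ones,
form an ordered field $\K$. By \emph{diagonalization} we mean letting a parameter
tend to its limit slowly enough with $i$.

The following bookkeeping is a form of the coarse dimension of \cite{Hru}. A
\emph{refinement} of a finite probability space is a probability measure of
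density $\la1$, for instance the result of conditioning on an event of
probability $\approx1$. A random variable $A$ is \emph{regular}, with exponent
$\h(A)$, if it takes $\la\delta^{-\h(A)}$ values, each with probability
$\la\delta^{\h(A)}$. Refinement preserves regularity and exponents. By dyadic
pigeonholing, a variable with $\delta^{-O(1)}$ values is regular on some
refinement. Similarly, we can make a random real number uniformly $\approx\delta^b$
for some $b$, or uniformly smaller than every power of $\delta$. By
diagonalization this can be done for countably many variables at once. We always
do so without comment, for all the variables and tuples that we consider.

The number $\h(A)$ is the limit of the Shannon entropy divided by
$\log(1/\delta)$. Hence $\h(A\mid C)=\h(A,C)-\h(C)$ obeys the chain rule and
decreases under further conditioning. For typical values of $C$, the conditional
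law of $A$ is regular with exponent $\h(A\mid C)$. We say that $C$
\emph{determines} $A$ if $\h(A\mid C)=0$. On a refinement, $A$ is then a function
of $C$.

\emph{Copies over $C$} are copies of the space which share $C$ and are
conditionally independent given $C$. A refinement of the space of copies induces
a refinement of each copy. Conversely, any further refinement of one copy lifts.

For a random vector $a\in\R^d$ with $|a|\la1$, let $a[s]$ be the dyadic cube of
side about $\delta^s$ containing it. We call $a$ \emph{dense at scale $s$ over
$C$} if $\h(a[s]\mid C)=ds$.

\subsection{Moderate maps and tame sets}

A smooth map on a ball of radius $\approx1$ is \emph{moderate} if each of its
derivatives is $\la1$. At any point it has a Taylor series over $\K$. On smaller
balls of radius $\approx1$ it is $\delta^{100}$-close in $C^1$ to a Taylor
polynomial of degree $\la1$. Restriction to one such ball is a refinement.

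A set or map is \emph{tame} if it is bounded by $\la1$ and is semi-algebraic of
complexity $\la1$. In a fixed number of variables, quantifier elimination and the
choice of sections increase complexity polynomially \cite{BPR}. So they preserve
tameness. A tame set of dimension $d$ is covered by $\la\rho^{-d}$ balls of radius
$\rho\le1$ \cite[Chapter 5]{YC}.

A tame map on a subset of $\R^d$ is moderate near each point outside a tame set
of measure at most $\lambda$, for any prescribed $\lambda\approx1$. Indeed, each
component has $\la1$ intervals of monotonicity on a coordinate line. So its first
derivatives exceed $\Lambda$ only on a tame set of measure $\la\Lambda^{-1}$.
Repeat this for higher derivatives, remove small neighborhoods of the boundaries
and singular sets, and diagonalize.

\begin{lemma}\label{calc}
Let $f$ depend only on $C$ and be moderate near the random point $a\in\R^d$.
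\begin{enumerate}
\item[(a)] If $a$ is dense at scale $s$ over $C$, and $|f(a)|\la\delta^\beta$ with
$0<\beta\le s$, then on a refinement $|\partial^\alpha f(a)|\la\delta^\beta$ for
all $\alpha$.
\item[(b)] If a $j\times j$ minor of $\nabla f(a)$ has size $\ga\delta^b$, then
\[
\h(f(a)[s]\mid C)\ge\h(a[s]\mid C)-(d-j)s-2db .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Fix a small $\epsilon>0$. In a typical cube $a[\epsilon]$ we have
$|f|\la\delta^\beta$ on a fraction $\approx1$ of the volume. Apply the Remez
inequality to a Taylor polynomial of fixed degree greater than $\beta/\epsilon$.
This gives $|\partial^\alpha f|\la\delta^{\beta-\epsilon|\alpha|}$ on the cube.
Now diagonalize.

(b) Combine the $j$ relevant components of $f$ with the $d-j$ remaining
coordinates. On suitable cubes of side $\approx\delta^b$, this map multiplies
distances by $\ga\delta^b$. Specifying the cube costs $db$, and so does the loss
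of resolution.
\end{proof}

\subsection{Multilinear Kakeya and its case of equality}

\begin{lemma}\label{greedy}
Let $u_1,\dots,u_q\in\R^N$ be random vectors of size $\la1$, and let $C$ be a
random variable. There are $0\le b_1\le\dots\le b_N\le\infty$ such that:
\begin{enumerate}
\item[(a)] on a refinement, for each $j$, all $u_l$ lie within $\delta^{b_j}$ of a
$(j-1)$-dimensional subspace depending only on $C$;
\item[(b)] on a refinement of the space of $N+1$ copies over $C$, there are
$v_1,\dots,v_N$ among the copies of the $u_l$ with
$|v_1\wedge\dots\wedge v_j|\approx\delta^{b_1+\dots+b_j}$ whenever $b_j<\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $v_j$ farthest from the span of its predecessors. Refine so that the
indices chosen are constant and the distances are $\approx\delta^{b_j}$. One copy
is not used. For each value of $C$, fix the other copies so as to maximize the
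conditional probability of this event. This gives (a) for the unused copy.
\end{proof}

We use Zhang's multilinear Kakeya inequality for varieties \cite{Zha}. Let
$\mathbb G_1,\dots,\mathbb G_j$ be finite families of algebraic curves of degree
at most $D$ in $\R^j$, $j\ge2$, and let $v_l$ denote unit tangents. Then, with the
outer sum over a tiling by unit cubes,
\begin{equation}\label{zhang}
\sum_Q\Big(\sum_{\gamma_l\in\mathbb G_l}\int_{\gamma_1\cap Q}\!\cdots\!
\int_{\gamma_j\cap Q}|v_1\wedge\dots\wedge v_j|\Big)^{\frac1{j-1}}
\lesssim\prod_l(D\,\#\mathbb G_l)^{\frac1{j-1}} .
\end{equation}

\begin{lemma}\label{ml}
Let $a\in\R^N$ be a random point and let $0\le b<s\le1$. For $l=1,\dots,j$, let
the variable $\Gamma_l$ specify a moderate unit speed curve passing within
$\delta^s$ of $a$, with tangent $v_l$ there. Suppose that
$|v_1\wedge\dots\wedge v_j|\ga\delta^b$.
\begin{enumerate}
\item[(a)] For every variable $C$,
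\[
\h(a[s]\mid C)\ge\sum_l\h(a[s]\mid\Gamma_l,C)-b .
\]
\item[(b)] If $b=0$, $\h(a[s]\mid\Gamma_l)=s$ for all $l$, and $\h(a[s])\le js$,
then on a refinement $a$ lies within $\delta^s$ of a fixed tame set of dimension
at most $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We may assume $j\ge2$, and we fix a typical value of $C$. With probability
$\gtrsim1$, a random projection $\pi:\R^N\to\R^j$ is bi-Lipschitz on the span of
the $v_l$. It is then bi-Lipschitz on arcs of length $\approx1$ of the curves. So
it suffices to treat $\pi a$, and we assume $N=j$.

Given $a[s]$, sample the pairs $(\Gamma_l,v_l)$ independently from their marginal
laws. We claim that the wedge is still $\ga\delta^b$ with probability $\gtrsim1$.
To see this, take one tuple from the joint law, and $2j^2$ independent samples of
each $v_l$. Among finitely many vectors, choose a basis of their span of maximal
volume. The other vectors have coefficients at most $1$ in this basis. By
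exchangeability, with probability at least $1/2$ every $v_l$ is such a combination
of its own samples. The claim follows by multilinearity.

Thus $\approx\delta^{-\h(a[s])}$ cubes each have
$\ga\delta^{-\sum_l\h(\Gamma_l\mid a[s])}$ transversal tuples. Replace the arcs by
polynomial arcs and apply \eqref{zhang} at a scale $\approx\delta^s$. The wedges
are essentially constant at this scale, since $b<s$. We get
\[
(j-1)\h(a[s])+\sum_l\h(\Gamma_l\mid a[s])-b\le\sum_l\h(\Gamma_l),
\]
which is (a) by the chain rule.

(b) We combine (a) with polynomial partitioning \cite{GK}, in the spirit of
\cite{GZ}. By the proof of (a), $\pi a$ is dense at scale $s$. Let $a'$ be one
coordinate of $a$, and fix a small $\epsilon>0$. Choose a polynomial of degree
about $\delta^{-\epsilon}$ on $\R^{j+1}$ such that $(\pi a,a')$ lies in each cell
with probability $\lesssim\delta^{(j+1)\epsilon}$.

Suppose that with probability at least $1/2$ this point is farther than
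$\delta^{s-\epsilon}$ from the zero set. Refine to this event and let $C$ be the
cell. Then $a[s]$ determines $C$, and $\h(C)\ge(j+1)\epsilon$. B\'ezout's theorem
gives $\h(C\mid\Gamma_l)\le\epsilon$. So (a) gives
$\h(a[s])\ge(j+1)\epsilon+j(s-\epsilon)>js$, which is false.

After diagonalization, $(\pi a,a')$ therefore lies in a tame set $T$ of volume
$\la\delta^s$. The points of $\R^j$ whose fiber in $T$ contains an interval of
length $\Lambda\delta^s$ form a tame set of measure $\la\Lambda^{-1}$. For a
suitable $\Lambda\approx1$, the dense point $\pi a$ avoids it with probability at
least $1/2$. Then $a'$ lies within $\delta^s$ of one of the finitely many boundary
points of the fiber. Do this for each coordinate in turn.
\end{proof}

\section{Proof of Theorem \ref{main}: Odd dimensions and the broad case}\label{s:odd}

\subsection{The extremal configuration}

Suppose that no $\kappa_n$ works. Then there are families $\Phi_i$ failing (3),
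with Kakeya sets of dimension less than $k+1+1/i$. By Proposition \ref{cert}(a)
and countable subadditivity, we may assume that all the arcs come from one
product $Z'\times I'$. We take it small. Then \eqref{ode} is defined near it, the
map $z\mapsto(X,p)$ is bi-Lipschitz, and
\begin{equation}\label{twotimes}
|\nabla_zX(z,t)u|+|\nabla_zX(z,t')u|\gtrsim_i|t-t'|\,|u| .
\end{equation}

Apply the usual dyadic pigeonholing to a cover of the Kakeya set. It gives
arbitrarily small $\delta$, and $\gtrsim_i\delta^{-m}|\log\delta|^{-2}$ curves
with $\delta$-separated directions. Each curve has
$\gtrsim_i\delta^{-1}|\log\delta|^{-2}$ marked times in $\delta\mathbb Z$. The
marked points lie in $\lesssim_i\delta^{-k-1-1/i}$ cubes of side $\delta$. Take
$\delta_i$ so small that these constants are $\approx1$, and that $X$, $F$, the
inverse of $z\mapsto(X,p)$, the chart and the coefficients in \eqref{sos} are
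moderate.

Let $(z,t)$ be a random marked pair, $\x=\Phi(z,t)$, and $Q=\x[1]$. Then
\begin{equation}\label{config}
\h(z)=\h(\xi[1])=m,\qquad \h(t\mid z)=1,\qquad \h(Q)\le k+1 .
\end{equation}
Given $Q$, the variables $z[s]$ and $p[s]$ determine each other for $s\le1$.

The identity \eqref{sos} has bounded size, so it can be reduced to $\K$. Since
$\K$ is ordered,
\begin{equation}\label{noformal}
\text{no point of $Z'\times I'$ admits a formal compressing graph over $\K$.}
\end{equation}
We will contradict this. One way to do so is the next lemma. Its use of
semi-algebraic sections and Jacobians follows Katz and Rogers \cite{KR}.

\begin{lemma}\label{graph}
Let $s>0$. There is no random $(z,t)\in Z'\times I'$ such that $(\xi,t)$ is dense
at scale $s$, $\h(\Phi(z,t)[s])\le(k+1)s$, and the chart coordinates of $z$ lie
within $\delta^s$ of a tame set of dimension at most $m$.
\end{lemma}

\begin{proof}
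Move $z$ onto the tame set, enlarging $Z'$ slightly if necessary. Outside a
lower dimensional tame set of directions, this set is a union of $\la1$ tame
graphs over $\xi$. Since $\xi$ is dense, we may refine so that $z=z(\xi)$ for one
moderate map. By Lemma \ref{calc}(b), all minors of order $k+2$ of the derivative
of $\Phi(z(\xi),t)$ are negligible. By Lemma \ref{calc}(a), so are all their
derivatives. The Taylor series of $z(\xi)$ contradicts \eqref{noformal}.
\end{proof}

\subsection{The curves through a point}

The next two lemmas are the broad--narrow argument of \cite{BG} in our notation.

\begin{lemma}\label{dich}
Let $0\le c<1$, and let $C$ be a function of $z$ which determines $z[c]$. There
are $0\le b_1\le\dots\le b_m\le1-c$ with the following properties. On a
refinement, $p$ lies within $\delta^{c+b_j}$ of an affine $(j-1)$-plane depending
only on $(Q,C)$. If $b_1+\dots+b_j<1-c$, then
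\begin{equation}\label{broad}
\h(z\mid Q,C)\le\h(z\mid C)-j(1-c)+b_1+\dots+b_j .
\end{equation}
\end{lemma}

\begin{proof}
Let $z_C$ be the center of $z[c]$, and put
$\tilde\x=(\delta^{-c}(X(z,t)-X(z_C,t)),\,t)$. These rescaled curves are moderate.
Apply Lemma \ref{greedy} over $(Q,C)$ to the tangent $\partial_t\tilde\x$. The
first exponent is $0$. Call the others $b_1,\dots,b_m$, truncated at $1-c$.
Part (a) of that lemma gives the planes. Part (b) gives $j+1$ curves through $Q$
whose rescaled tangents have wedge $\approx\delta^{b_1+\dots+b_j}$. By
Lemma \ref{ml}(a),
\[
\h(\tilde\x[1-c]\mid C)\ge(j+1)(1-c)-b_1-\dots-b_j .
\]
The pair $(Q,C)$ determines $\tilde\x[1-c]$, and
$\h(Q\mid\tilde\x[1-c],C)\ge\h(t\mid z,t[1-c])=c$. Now use
$\h(z\mid Q,C)=\h(z\mid C)+1-\h(Q\mid C)$.
\end{proof}

\begin{lemma}\label{univ}
The function $\mu(c)=\h(z\mid Q,z[c])$ satisfies $\mu(c)\le(m-k)(1-c)$. Moreover
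$\mu(0)=m-k$ and $\h(Q)=k+1$.
\end{lemma}

\begin{proof}
Separation of directions gives $\mu(c)\le\h(z\mid z[c])\le m(1-c)$. Let
$c<1-k\epsilon$, and apply Lemma \ref{dich} with $C=z[c]$. If $b_k\le\epsilon$,
then $\mu(c)\le(m-k)(1-c)+k\epsilon$. Otherwise
$\mu(c)\le(k-1)\epsilon+\mu(c+\epsilon)$. Since $k-1\le m-k$, the inequality
follows by iterating and letting $\epsilon\to0$. Finally
$\mu(0)=m+1-\h(Q)\ge m-k$ by \eqref{config}.
\end{proof}

\subsection{The broad case}

Let $b\le1$ be the largest number such that, on some refinement, $p$ lies within
$\delta^b$ of an affine $(k-1)$-plane $\Pi=\Pi(Q)$. The maximum exists by
diagonalization. We pass to such a refinement.

Suppose that $b=0$. The proof of Lemma \ref{dich} gives $k+1$ curves through $Q$
with wedge $\approx1$. By Lemma \ref{ml}(b), $\x$ lies within $\delta$ of a tame
set of dimension at most $k+1$. Let $T$ be a sufficiently large neighborhood of
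this set, of radius $\approx\delta$.

Replace $\Phi$ by a piecewise polynomial approximation for the moment. A typical
curve of the configuration spends time $\approx1$ in $T$, and does so in $\la1$
intervals. It therefore stays in $T$ on an interval of some fixed length
$\lambda\approx1$. So do all curves of $Z'$ at distance at most $\delta$ from it.
The curves with this property form a tame set, whose directions have measure
$\approx1$. Choose a tame section $z(\xi)$ of it. Take a random direction and a
random time in the corresponding interval, discretized at scale $\delta$. This
contradicts Lemma \ref{graph} with $s=1$.

Hence $b>0$. Then
\[
m-k=\mu(0)\le(k-1)b+\mu(b)\le(k-1)b+(m-k)(1-b),
\]
which is false if $m=2k$. This proves Theorem \ref{main} for odd $n$.

\section{Proof of Theorem \ref{main}: Even dimensions}\label{s:even}

We now have $m=2q+1$, $k=q+1$ and $b>0$. Also $\mu(c)\le q(1-c)$, with equality at
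$c=0$.

\subsection{Full pencils and their twisting}

Suppose that $\mu(c)=q(1-c)$. Suppose also that $p$ lies within $\delta^{c'}$ of a
$q$-plane depending on $(Q,z[c])$, where $c\le c'\le1$. For $c\le s\le c'$ we have
$\mu(c)=\h(z[s]\mid Q,z[c])+\mu(s)$. The two terms are at most $q(s-c)$ and
$q(1-s)$, so
\begin{equation}\label{full}
\h(z[s]\mid Q,z[c])=q(s-c),\qquad\mu(s)=q(1-s).
\end{equation}
In other words, the slopes fill the plane. The same count shows that they cannot
lie near a $(q-1)$-plane if $c'>c$.

It follows that if $\mu(c)=q(1-c)$ and $(Q,z[c])$ determines $C$, then $b_q=0$ in
Lemma \ref{dich}. Use \eqref{broad} with $j=k$, or with $j=q$ if $b_k=1-c$. Since
$\h(z\mid C)=m-\h(C)$, we get
\begin{equation}\label{terminal}
\h(C)\le mc+b_k .
\end{equation}

Identify $u\in\R^{2m}$ with the Jacobi field $J=\nabla_zX(z,\cdot)u$, which solves
$\ddot J=F_XJ+F_p\dot J$. Let $e_1,\dots,e_q$ be orthonormal vectors parallel to
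$\Pi(Q)$. Let $u_l$ be the Jacobi field with $J(t)=0$ and $\dot J(t)=e_l$.

Let $\tau\le1$ be the largest number such that, on some refinement, all $u_l$ lie
within $\delta^\tau$ of a $2q$-dimensional subspace $W=W(z)$. We pass to such a
refinement. Two copies of $t$ over $z$ are at distance $\approx1$. So by
\eqref{twotimes}, the $u_l$ cannot be negligibly close to a subspace of dimension
$2q-1$ depending on $z$. By Lemma \ref{greedy} and the maximality of $\tau$, if
$\tau<1$ there are copies $v_1,\dots,v_m$ over $z$ of vectors $u_l$ with
\begin{equation}\label{twist}
|v_1\wedge\dots\wedge v_m|\ga\delta^\tau
\end{equation}
on a refinement. Put $\sigma=\min(\tau,b)$. Let $W[\beta]$ denote $W$ rounded to a
$\delta^\beta$-net of the Grassmannian.

\begin{lemma}[Parallel transport]\label{transport}
Let $\tau>0$. After a refinement, we can split the coordinates as
$X=(a,a')\in\R^q\times\R^{m-q}$ and find a matrix $A(t)$ with the following
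properties. It depends on $z$ and is moderate near the random time. Put
$N=(-A,\mathrm{Id})$. At the random time, up to errors $\la\delta^\sigma$:
\begin{enumerate}
\item[(a)] $NJ$ and all its derivatives vanish, for unit $J\in W$;
\item[(b)] $\Pi$ is parallel to $\ker N$;
\item[(c)] $\dot A-\frac12NF_p\binom{\mathrm{Id}}{A}$ and all its derivatives
vanish.
\end{enumerate}
Moreover $(z[\sigma],W[\sigma],t[\sigma])$ determines $A[\sigma]$, and
$(Q,z[\beta])$ determines $W[\beta]$ for $\beta\le\sigma$.
\end{lemma}

\begin{proof}
The map $J\mapsto J(t)$ on $W$ has $q$ singular values $\la\delta^\sigma$. The
other $q$ are $\approx1$. If not, the maps at two independent times would be
negligible on a common unit vector, contrary to \eqref{twotimes}. Fix a $q\times q$
minor of size $\approx1$, and let $a$ be its rows. Define $A(t)$ by requiring that
$N$ annihilate the corresponding $q$ columns. Then $|NJ|\la\delta^\sigma$ at the
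random time, and this determines $A[\sigma]$ as claimed. The time is dense over
$z$, so (a) follows from Lemma \ref{calc}(a).

Apply (a) to the element of $W$ nearest to $u_l$. The first derivative gives
$Ne_l=0$, which is (b). The second gives $2\dot Ne_l+NF_pe_l=0$. Together with
Lemma \ref{calc}(a), this is (c). Finally, $W$ lies within $\delta^\sigma$ of the
$2q$-dimensional space
\begin{equation}\label{W}
\{J:NJ=0,\ \dot NJ+N\dot J=0\text{ at time }t\}.
\end{equation}
By (b) and (c), this space can be computed from $z$, $t$ and $\Pi$.
\end{proof}

\subsection{Descent through the angular scales}

Fix $0\le\beta\le\tau$. For $0<c\le1-\beta$ put $\beta_c=\min(\beta,c)$. Let $C^c$
record $z[c]$, $W[\beta_c]$, and the projection of $z$ to $W[\beta_c]^\perp$ up to
$\delta^{c+\beta_c}$. Thus $C^c$ is a function of $z$ which places $z$ in a thin
box parallel to $W$. For $\beta=0$ it is equivalent to $z[c]$.

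\begin{proposition}\label{descent}
Let $c_*>0$ and $\beta\le c_*\le b-\beta$.
\begin{enumerate}
\item[(a)] For every small $\epsilon>0$ there is $c\in[c_*-\epsilon,1-\beta]$ with
$\h(C^c)\le mc+\beta+2\epsilon$.
\item[(b)] If $\beta=\tau$, then $\h(C^{c_*})\le mc_*+\tau$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Call $c$ \emph{terminal} if the inequality in (a) holds. Put
$c_j=c_*+(j-2)\epsilon$. We show that if none of $c_1,\dots,c_j$ is terminal, then
every refinement has a further refinement on which the following holds.
\begin{enumerate}
\item[$(*)_j$] We have $c_j+\beta+2\epsilon\le1$ and $\mu(c_j)=q(1-c_j)$. The
slope $p$ lies within $\delta^{c_j+\beta+2\epsilon}$ of a $q$-plane
$\Pi^j(Q,z[c_j])$, whose angle with $\Pi$ is $\la\delta^{\beta+\epsilon}$.
\end{enumerate}
This cannot hold for all $j$, so (a) will follow.

For $j=0$ take $\Pi^0=\Pi$. Assume $(*)_j$ and put $c=c_{j+1}$. By \eqref{full},
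$\mu(c)=q(1-c)$. Consider two curves with the same $(Q,z[c])$. Their slopes differ
by a vector of size $\la\delta^c$ parallel to $\Pi$, up to an error
$\la\delta^{c+\beta}$. By Taylor's formula, their parameters differ by a vector of
size $\la\delta^c$ in the span of the $u_l$, up to an error
$\la\delta^{c+\beta}+\delta^{2c}$. Together with Lemma \ref{transport}, which is
not needed if $\beta=0$, this shows that
\begin{equation}\label{det}
(Q,z[c])\text{ determines }C^c .
\end{equation}

Apply Lemma \ref{dich} with $C=C^c$. If $c$ is not terminal, \eqref{terminal}
gives $\beta+2\epsilon<b_k\le1-c$. This provides $\Pi^{j+1}$. Given $(Q,z[c])$,
the slope lies in a ball of radius $\la\delta^c$, and within
$\delta^{c+\beta+\epsilon}$ of both $\Pi^j$ and $\Pi^{j+1}$. If their largest angle
were $\approx\delta^\theta$ with $\theta<\beta+\epsilon$, we would get
\[
\h(z[c+\beta+\epsilon]\mid Q,z[c])\le(q-1)(\beta+\epsilon)+\theta,
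\]
contrary to \eqref{full}. This proves $(*)_{j+1}$.

(b) Here $\tau\le b/2<1$. Work on the space of copies on which \eqref{twist}
holds, and make the above refinements in each copy. The exponents are the same in
all copies. Let $c_L$ be the first terminal number with $L\ge1$. Let $c=c_j$ with
$2\le j<L$, so that $\beta_c=\beta$. Put $s=c+\beta+\epsilon$.

Each vector in \eqref{twist} is some $u_l$ in some copy. In that copy, let $e$ be
the projection of $e_l$ to the direction of $\Pi^j$. Let $\Gamma$ record $Q$,
$z[c]$, and the line $p+\R e$ up to $\delta^s$. The curves through the center of
$Q$ with slopes on this line form a moderate curve in $z$-space. It passes within
$\delta^s$ of $z$, in a direction within $\delta^{\beta+\epsilon}$ of that of
$u_l$. Given $(Q,z[c])$, the line has exponent at most $(q-1)(\beta+\epsilon)$. So
\eqref{full} and \eqref{det} give $\h(z[s]\mid\Gamma,C^c)\ge\beta+\epsilon$.
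Lemma \ref{ml}(a) yields
\[
\h(z[s]\mid C^c)\ge m(\beta+\epsilon)-\beta=2q\beta+m\epsilon .
\]
On the other hand, $C^{c+\epsilon}$ determines $C^c$, and
$\h(z[s]\mid C^{c+\epsilon})\le2q\beta$. Hence
$\h(C^{c+\epsilon})\ge\h(C^c)+m\epsilon$.

If $L\ge2$, summation gives $\h(C^{c_*})\le mc_*+\tau+2\epsilon$. If $L=1$, the
same holds with an error $O_n(\epsilon)$, because
$\h(C^{c_2}\mid C^{c_1})=O_n(\epsilon)$. Let $\epsilon\to0$.
\end{proof}

\subsection{The case $\tau=0$}

Proposition \ref{descent}(b) gives $\h(z[b])\le mb$. Construct curves in $z$-space
as in its proof, now with $c=0$, $s=b$ and the plane $\Pi$. They satisfy
$\h(z[b]\mid\Gamma)=b$, and their wedge is $\approx1$ by \eqref{twist}. By
Lemma \ref{ml}(b), $z$ lies within $\delta^b$ of a tame set of dimension at most
$m$. Also, by \eqref{full},
\[
\h(\x[b])\le\h(z[b],t[b])-\h(z[b]\mid Q)\le(m+1-q)b=(k+1)b .
\]
This contradicts Lemma \ref{graph}.

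\subsection{The case $\tau>0$: The lifted configuration is small}

Write $p=(\alpha,A\alpha+B)$, which defines $\alpha$ and $B$. Put $y=(\x,A,B)$ and
$\omega=(y,\alpha)$. Thus $y$ is a point with a tangent $k$-plane, and $\omega$
adds a direction in that plane. By Lemma \ref{transport}, each of $Q$ and
$(z,t[\sigma])$ determines $y[\sigma]$.

\begin{lemma}\label{small}
We have $\h(\omega[\sigma])<(2q+4)\sigma$. Moreover, all singular values of the
projection $\xi:W\to\R^m$ are $\approx1$.
\end{lemma}

\begin{proof}
If $\tau\le b/2$, then $\sigma=\tau$. Proposition \ref{descent}(b) with $c_*=\tau$
gives $\h(z[\sigma],W[\sigma])\le(m+1)\sigma$. Hence
$\h(\omega[\sigma])\le(m+2)\sigma=(2q+3)\sigma$.

If $\tau>b/2$, then $b<2\sigma$. Suppose first that $b<1$. By the maximality of
$b$, the proof of Lemma \ref{dich} gives $k+1$ curves through $Q$ with wedge
$\ga\delta^b$. Since $\h(Q\mid z,y[\sigma])=1-\sigma$, Lemma \ref{ml}(a) gives
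\[
\h(Q\mid y[\sigma])\ge(k+1)(1-\sigma)-b .
\]
If $b=1$, the same bound follows by using $k$ curves with wedge $\approx1$. So
$\h(y[\sigma])\le(k+1)\sigma+b<(k+3)\sigma$. The variable $\alpha$ adds at most
$q\sigma$, and the first claim follows.

Suppose that a singular value of $\xi|_W$ is $\la\delta^\beta$, where we may assume
$0<\beta<\min(\tau,b/2)$. Take $c$ from Proposition \ref{descent}(a), with
$c_*=b/2$ and $\epsilon$ small. Given $C^c$, the direction lies in a box with
$m-2$ sides $\la\delta^c$ and two sides $\la\delta^{c+\beta}$. Since $\xi$ is
dense, $\h(C^c)\ge mc+2\beta$. This is a contradiction.
\end{proof}

Define $G(\omega)=NF(\x,p)$, and the vector fields
\[
V=\partial_t+\alpha\cdot\partial_a+(A\alpha+B)\cdot\partial_{a'}
+\tfrac12G_\alpha\cdot\partial_A+(G-\tfrac12G_\alpha\alpha)\cdot\partial_B,
\qquad S=V+F^a\cdot\partial_\alpha .
\]
Here $F^a$ consists of the first $q$ components of $F$. We call
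$S,\partial_{\alpha_1},\dots,\partial_{\alpha_q}$ the \emph{basic fields}. For each
basic field there is a variable $\Gamma$ which specifies an integral curve passing
within $\delta^\sigma$ of $\omega$, and which satisfies
\begin{equation}\label{moves}
\h(\omega[\sigma]\mid\Gamma)=\sigma .
\end{equation}
For $S$, take $z$ and a time interval of length $\approx1$, and use
Lemma \ref{transport}(c). For $\partial_{\alpha_l}$, take $Q$ and the other
coordinates of $\alpha[\sigma]$, and use \eqref{full}.

Fix a point of the configuration. The Taylor series of the basic fields there
generate a Lie algebra $\mathfrak g$ over $\K$. Choose
$Y_1,\dots,Y_o\in\mathfrak g$ whose values form a basis of $\mathfrak g(0)$.
Composing their flows parametrizes a formal submanifold $O$ of dimension $o$, the
formal version of Nagano's orbit \cite{Nag}. By the Poincar\'e--Birkhoff--Witt
theorem, a series vanishes on $O$ exactly when it and all its iterated derivatives
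along the basic fields vanish at the origin. In particular, $\mathfrak g$ is
tangent to $O$.

\begin{lemma}\label{orbit}
After a refinement, any given countable collection of moderate functions which are
negligible at $\omega$ vanishes on $O$. Moreover $\dim O\le2q+3$.
\end{lemma}

\begin{proof}
By \eqref{moves} and Lemma \ref{calc}(a), the derivative of such a function along
a basic field is again negligible. This gives the first claim.

For the second we use the method of refinements \cite{Chr,TW}. Consider
compositions
\[
\Theta(\lambda)=e^{\lambda_jY^j}\cdots e^{\lambda_1Y^1}\omega
\]
of basic flows such that some $j\times j$ minor $\Delta$ of $\nabla\Theta$ has a
non-zero Taylor series over $\K$. Take one with $j$ maximal. Over the fraction
field of $\K[[\lambda]]$, every basic field along $\Theta$ is then a combination
of the $\partial_{\lambda_l}\Theta$. The same follows for brackets, so $j\ge\dim O$.
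By our convention on refinements, the same derivative of $\Delta$, of order $r$
say, has size $\approx1$ at $\lambda=0$ for all points of the configuration.

Fix a small $\epsilon>0$ and put $\omega^0=\omega$. Obtain $\omega^l$ from
$\omega^{l-1}$ by resampling the configuration, conditionally on
$\omega^{l-1}[\epsilon]$ and on the variable $\Gamma$ belonging to $Y^l$. Then
$\omega^j$ lies within $\delta^\sigma$ of $\Theta(\lambda)$, for a random $\lambda$
with $|\lambda|\la\delta^\epsilon$. By \eqref{moves}, $\delta^{-\epsilon}\lambda$
is dense at scale $\sigma-\epsilon$ over $\omega^0$. Lemma \ref{calc}(a), applied
to $\Delta(\delta^\epsilon\,\cdot)$, shows that
$|\Delta(\lambda)|\ga\delta^{r\epsilon}$. Then Lemma \ref{calc}(b) gives
\[
\h(\omega[\sigma])=\h(\omega^j[\sigma])\ge j(\sigma-\epsilon)-2jr\epsilon .
\]
Let $\epsilon\to0$ and use Lemma \ref{small}.
\end{proof}

\subsection{The case $\tau>0$: Vanishing of the curvatures}

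All computations now take place on $O$. Linear independence is understood over its
field of fractions. Let $\theta=da'-A\,da-B\,dt$. Write $\alpha_0=1$ and $A_0=B$,
and let $A_1,\dots,A_q$ be the columns of $A$. Call a vector field $Y$
\emph{vertical} if it has only $A$- and $B$-components. For such a field,
\begin{equation}\label{vert}
\theta([Y,S])=\sum_{l=0}^q\alpha_l\,YA_l .
\end{equation}
Put $V_l=[\partial_{\alpha_l},V]$ for $1\le l\le q$, and
$V_0=V-\sum_{l\ge1}\alpha_lV_l$. These fields and the $\partial_{\alpha_l}$ are
tangent to $O$ and are annihilated by $\theta$. They span a distribution
$\mathcal H$ of rank $2q+1$, on which $dt,da,d\alpha$ are independent.

\medskip
\noindent\textbf{Step 1: $G$ is quadratic in $\alpha$.}
This is the vanishing of the Douglas curvature on our planes. Suppose that
$\psi=\frac12\partial_{\alpha_i}\partial_{\alpha_j}G_\alpha$ has a non-zero column
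$\psi_l$. The field
\[
Y=[\partial_{\alpha_i},V_j]=\psi\cdot\partial_A-(\psi\alpha)\cdot\partial_B
\]
is vertical and non-zero, and the right side of \eqref{vert} vanishes for it. For
the vertical field $Y'=[\partial_{\alpha_l},Y]$, the right side equals
$-\psi_l\ne0$. Hence $Y$, $Y'$ and $[Y',S]$ are independent modulo $\mathcal H$.
This gives $\dim O\ge2q+4$, contrary to Lemma \ref{orbit}.

So $G=\sum_{i,l=0}^qG_{il}\alpha_i\alpha_l$ on $O$, with $G_{il}$ symmetric and
independent of $\alpha$. The $V_i$ commute with $\partial_\alpha$, and
\[
V_ia'=A_i,\qquad V_iA_l=G_{il}.
\]
It follows that $[V_i,V_j]$ is vertical. Its components
$R_{ijl}=[V_i,V_j]A_l=V_iG_{jl}-V_jG_{il}$ have zero cyclic sum.

\medskip
\noindent\textbf{Step 2: $R=0$.}
This is the vanishing of the Weyl curvature on our planes. Let $\mathcal L_S$ be
the Lie derivative. The function $(\mathcal L_S^j\theta)(\partial_{\alpha_l})$ is
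the $j$th derivative of $NJ$ along the flow of $S$, for a Jacobi field with
$J(t)=0$ and $\dot J(t)\in\ker N$. This $J$ lies in \eqref{W}. So the function is
negligible by Lemma \ref{transport}, and it vanishes on $O$ by Lemma \ref{orbit}.

By the Leibniz rule, $\theta$ then annihilates the module spanned by $S$ and all
$\operatorname{ad}_S^j\partial_{\alpha_l}$. This module contains $\mathcal H$ and is
invariant under $\operatorname{ad}_S$. It therefore contains
$\sum_i\alpha_i[V_i,V_j]$. Now \eqref{vert} gives
$\sum_{i,l}\alpha_i\alpha_lR_{ijl}=0$ for every $j$. Since $R$ is independent of
$\alpha$, we get $R_{ijl}=-R_{lji}$. Thus $R$ is totally antisymmetric. Its cyclic
sum is zero, so $R=0$.

\medskip
\noindent\textbf{Step 3: Conclusion.}
The distribution $\mathcal H$ is involutive on $O$, and so equals $TO$. Hence $\x$
has rank $k$ on $O$. The parameter $z$ is a function of $(\x,p)$ and is constant
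along $S$. Its differential maps the span of
$\partial_{\alpha_1},\dots,\partial_{\alpha_q},V_1,\dots,V_q$ onto \eqref{W}. So the
image of $O$ in $z$-space is a formal submanifold of dimension $2q=m-1$, tangent to
the reduction of $W$. The map $X(\cdot,t)$ has rank $k-1$ on it.

The equations of the chart vanish on the configuration. By Lemma \ref{orbit}, this
submanifold therefore lies in the chart. By Lemma \ref{small}, it is a graph over
$m-1$ of the $\xi$-variables. So it is a formal compressing graph, contrary to
\eqref{noformal}. This completes the proof of Theorem \ref{main}.

\section{Proof of Theorem \ref{tg}}

This is a version for sprays of Cartan's axiom of planes. Flat families clearly
satisfy the totally geodesic condition. For the converse, let $\partial_v$ denote
differentiation of $F$ with respect to the slope in the direction $v$, and put
\[
T=F_X+\tfrac14F_p^2-\tfrac12\tfrac{d}{dt}F_p .
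\]
Fels \cite{Fel} proved that for $m\ge2$ the system \eqref{ode} is locally
equivalent to $\ddot X=0$ exactly when the trace-free parts of $T$ and
$\nabla_p^3F$ vanish. Equivalently,
\begin{equation}\label{fels}
v\wedge Tv=0\quad\text{and}\quad v\wedge\partial_v^3F=0
\end{equation}
for all $v\in\R^m$.

Let $\{g=0\}$ be a totally geodesic surface tangent to $(p,1)$ and $(v,0)$, where
$g$ is a submersion to $\R^{m-1}$. We show that \eqref{fels} holds for this $v$.
The matrix $N=\nabla_Xg$ has kernel $\R v$. Differentiate $g=0$ twice along the
curve of slope $p+\lambda v$. This shows that $NF(\x,p+\lambda v)$ is quadratic in
$\lambda$, which gives the second equation.

Along the curve of slope $p$, let $P$ be an invertible solution of
$\dot P=\frac12F_pP$. Writing $J=Pu$ turns the Jacobi equation into
$\ddot u=P^{-1}TPu$. Put $\tilde N=NP$. At any given time, the pencil of curves in
the surface gives a solution with $u=0$ and $\dot u\ne0$ at that time, and with
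$\tilde Nu\equiv0$. Differentiating this identity twice shows that the derivative
of $\tilde N$ vanishes on $\ker\tilde N$. So this line is constant. It contains $u$
and $\ddot u$, and the first equation follows.

Under the totally geodesic condition, \eqref{fels} therefore holds for all $v$. If
$n=3$, its left sides are binary forms of degrees two and four, so five distinct
directions $v$ suffice. \qed

\end{document}
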